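\documentclass{amsart}
\usepackage{amsmath,amsthm,amssymb}
\usepackage[colorlinks=true]{hyperref}

\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\Sp}{\mathbb{S}}
\newcommand{\la}{\lambda}
\newcommand{\pa}{\partial}
\newcommand{\CM}{\mathcal{M}}
\newcommand{\CR}{\mathcal{R}}
\newcommand{\CD}{\mathcal{D}}
\newcommand{\loc}{\mathrm{loc}}

\numberwithin{equation}{section}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\newtheorem{rem}[thm]{Remark}

\title[John's blow-up theorem in all dimensions]
{John's blow-up theorem for semilinear wave equations in all dimensions}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
F. John proved in 1979 that, in three space dimensions and for
$1<p<1+\sqrt2$, zero is the only global solution of $\Box u=|u|^p$ with
compactly supported data. We extend this theorem to every dimension $n\ge2$
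and every power up to and including the Strauss exponent. No sign, moment,
size or symmetry condition is placed on the data. We prove the same statement
for derivative nonlinearities up to the Glassey exponent, and for weakly
coupled systems up to their critical curve. A nonnegative radial potential of
at most inverse-square size is allowed throughout. The proof tests the
equation against a one-parameter family of positive solutions of the linear
problem, and then continues the resulting identity to negative values of the
parameter.
\end{abstract}

\maketitle

\section{Introduction}

This paper asks which initial data lead to blow-up for semilinear wave
equations at or below the critical power. Among compactly supported data, the
answer will be: all of them except zero.

To fix the setting, let $n\ge2$, $r=|x|$ and $P=\pa_t^2-\Delta+V(r)$, where
\begin{equation}\label{V}
V\in C([0,\infty)),\qquad 0\le V(r)\le K(1+r)^{-2}
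\end{equation}
for some $K\ge0$. The case of main interest is $V=0$. We study
\begin{equation}\label{main}
\left\{\begin{aligned}
&Pu=F,\qquad (t,x)\in(0,\infty)\times\R^n,\\
&u(0,x)=f(x),\qquad u_t(0,x)=g(x),
\end{aligned}\right.
\end{equation}
where $F\ge0$ is a power of the solution or of its derivatives. All functions
are real valued. Our only assumption on the data is that $f,g\in L^1(\R^n)$
vanish for $|x|>R$, for some $R>0$. The Strauss exponent $p_S(n)$ is the
positive zero of
\[
\gamma(p,n)=2+(n+1)p-(n-1)p^2,
\]
and the Glassey exponent is $p_G(n)=1+\frac2{n-1}$.

It is easy to see where the customary sign conditions come from. If $\phi_\la$
is a positive solution of $\Delta\phi_\la=(\la^2+V)\phi_\la$, then
$\Phi_\la=e^{-\la t}\phi_\la$ solves $P\Phi_\la=0$. For $\la>0$ the quantity
\begin{equation}\label{rad}
\CR(\la)=\int_{\R^n}(g+\la f)\phi_\la\,dx
+\int_0^\infty\!\!\int_{\R^n}F\,\Phi_\la\,dx\,dt\in(-\infty,\infty]
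\end{equation}
measures the wave that $u$ sends to infinity. If it is not zero, this wave
feeds the nonlinearity and causes blow-up. A sign condition on the data
guarantees $\CR(\la)>0$. For general data the two terms in \eqref{rad} may
cancel, and for large data the second term is not a perturbation of the first.
What has to be shown is that they cannot cancel for all $\la$ at once.

We work with the following solutions. Put
\[
\Gamma^+=\{t\ge0,\ |x|\le t+R\},\qquad \Gamma^-=\{t\ge0,\ |x|\le R-t\}.
\]

\begin{defn}\label{def}
Let $u,F\in L^1_\loc([0,\infty)\times\R^n)$. We call $u$ a \emph{global weak
solution} of \eqref{main} if $u$ vanishes outside $\Gamma^+$ and
\begin{equation}\label{weak}
\iint F\,\Psi\,dx\,dt+\CD(\Psi)=\iint u\,P\Psi\,dx\,dt,\qquad
\CD(\Psi):=\int_{\R^n}(g\Psi-f\Psi_t)\big|_{t=0}\,dx,
\end{equation}
for every $\Psi\in C^2_c([0,\infty)\times\R^n)$.
\end{defn}

Then $F$ also vanishes outside $\Gamma^+$, so \eqref{weak} holds for every
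$C^2$ function $\Psi$ that vanishes for large $t$. For $C^2$ solutions of the
equations below, the support condition follows from the usual energy argument
in backward cones.

We now describe the earlier work and our results for three kinds of
nonlinearity.

\medskip
{\bf (I) Power nonlinearity $F=|u|^p$}
\medskip

Let $V=0$. For $n=3$ and $1<p<1+\sqrt2=p_S(3)$, John \cite{J79} proved that a
global solution of $\Box u\ge|u|^p$ is supported in $\Gamma^-$. He deduced
that a global solution of $\Box u=|u|^p$ with compactly supported data is
identically zero. The proof relies on two properties of the fundamental
solution: it is positive, and it obeys the strong Huygens principle. The first
fails for $n\ge4$ and the second fails for $n=2$.

The range of powers was later determined in every dimension. Blow-up for
$p<p_S(n)$ is due to Glassey \cite{Gl} for $n=2$ and to Sideris \cite{Si} for
$n\ge4$; see also Kato \cite{Ka}. The power $p=p_S(n)$ was treated by Schaeffer
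\cite{Sc} for $n=2,3$, and by Yordanov and Zhang \cite{YZ06} and Zhou
\cite{Z07} for $n\ge4$. In the other direction, Georgiev, Lindblad and Sogge
\cite{GLS} obtained global solutions for small data when
$p_S(n)<p\le1+\frac4{n-1}$.

Outside dimension three these blow-up theorems concern special data. They
assume that the data, or some of their integrals, have a sign. For example,
$f,g\ge0$ in \cite{YZ06}, and $\int g\,dx>0$ in the later work of Ikeda,
Sobajima and Wakasa \cite{ISW}. Data of variable sign have been treated in the
form $\varepsilon(f,g)$ with $\varepsilon\to0$, as in Lindblad \cite{Li}, but
the admissible size of $\varepsilon$ then depends on the profile. To our
knowledge, whether John's theorem itself holds has remained open in every
dimension $n\ge2$ other than three.

For $V\ge0$, blow-up with nonnegative data was proved by Yordanov and Zhang
\cite{YZ05} for short range potentials, and by Dai, Kubo and Sobajima
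\cite{DKS} for the exact inverse-square potential. Lai, Liu, Tu and Wang
\cite{LLTW} treated general radial damping terms and potentials of critical
decay, with $f=0$, $g\ge0$ and $p$ below the critical power. See \cite{ITW} for
recent work on the critical power with a short range potential.

Our main result removes all conditions on the data.

\begin{thm}\label{thmS}
Let $n\ge2$ and $1<p\le p_S(n)$, and let $V$ satisfy \eqref{V}. Let $u$ be a
global weak solution of \eqref{main} with $F\ge|u|^p$.
\begin{enumerate}
\item[(a)] Both $u$ and $F$ vanish almost everywhere outside $\Gamma^-$.
\item[(b)] If $F=|u|^p$ and
$u\in L^{\frac{2(n+1)}{n-1}}_\loc([0,\infty)\times\R^n)$, then $u=0$ and
$f=g=0$.
\end{enumerate}
\end{thm}

The class in (b) contains the classical solutions and, by Sobolev embedding,
the solutions in $C([0,\infty);H^1)$. So every nonzero solution of either kind
with compactly supported data has a finite lifespan.

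\begin{rem}
Let $V=0$. By \cite{GLS}, the exponent $p_S(n)$ cannot be raised. The set
$\Gamma^-$ in (a) cannot be made smaller: $u=\varepsilon(R-t-|x|)_+$ satisfies
$\Box u=\varepsilon(n-1)|x|^{-1}\mathbf 1_{\Gamma^-}\ge|u|^p$ for small
$\varepsilon>0$. Some condition at spatial infinity is needed, since a suitable
multiple of $(1+t)^{-2/(p-1)}$ is a global solution.
\end{rem}

\medskip
{\bf (II) Derivative nonlinearity $F=a_0|u_t|^p+a_1|\nabla u|^p$}
\medskip

John \cite{J81} also proved that every nonzero solution of $\Box u=u_t^2$ in
three dimensions with compactly supported data blows up. Blow-up for
$p\le p_G(n)$ in other dimensions was obtained under positivity assumptions;
see Agemi \cite{Ag}, Rammaha \cite{Ra}, Zhou \cite{Z01} and \cite{ISW}. Just
above $p_G(n)$, small radial data give global solutions \cite{HWY}. Even for
$n=3$ and $p=2$, compact support cannot be replaced by finite energy: Yu
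constructed nonzero solutions of finite energy for all $t\ge0$, as explained in
\cite{BSY}.

\begin{thm}\label{thmG}
Let $n\ge2$ and $1<p\le p_G(n)$, and let $V$ satisfy \eqref{V}. Let
$a_0,a_1\ge0$ with $a_0+a_1>0$, and let
$u\in W^{1,p}_\loc([0,\infty)\times\R^n)$ be a global weak solution of
\eqref{main} with $F=a_0|u_t|^p+a_1|\nabla u|^p$. Then $u$ vanishes almost
everywhere outside $\Gamma^-$. If $u$ is locally Lipschitz on
$[0,\infty)\times\R^n$, then $u=0$.
\end{thm}

\medskip
{\bf (III) Weakly coupled systems}
\medskip

Consider finally
\begin{equation}\label{sys}
Pu=|v|^p,\qquad Pv=|u|^q,\qquad p\ge q>1,
\end{equation}
and set
\[
\Lambda=\frac{p+2+q^{-1}}{pq-1}.
\]
For $V=0$, the critical curve $\Lambda=\frac{n-1}2$ was found by Del Santo,
Georgiev and Mitidieri \cite{DGM}. For blow-up on the curve, see \cite{AKT}
when $n=3$, and \cite{KTW,ISW} for other dimensions under positivity
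assumptions.

\begin{thm}\label{thmsys}
Let $n\ge2$ and $\Lambda\ge\frac{n-1}2$, and let $V$ satisfy \eqref{V}. Let
$u,v$ be global weak solutions of the two equations in \eqref{sys}, with
integrable data vanishing for $|x|>R$. Then $u$ and $v$ vanish almost
everywhere outside $\Gamma^-$. If they are locally bounded on
$[0,\infty)\times\R^n$, then $u=v=0$.
\end{thm}

\begin{rem}
The proofs argue by contradiction and give no estimate of the lifespan. They
use the sign and the symmetry of $V$, and do not cover damping terms.
\end{rem}

Our starting point is the method of Lai, Liu, Tu and Wang \cite{LLTW}, which
builds on \cite{YZ05,YZ06,ISW,LT}. One constructs the positive eigenfunctions
$\phi_\la$, with bounds uniform for small $\la$, and tests the equation against
$\phi_0$, against $\Phi_\la$, and against a superposition of the $\Phi_\la$. We
use these test functions to prove an identity: a global solution must satisfy
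$\CR(\la)=0$ for all $\la\in(0,1]$.

The new step is to exploit this identity as $\la$ varies. The first term of
\eqref{rad} is an entire function of exponential type at most $R$. The second
behaves like the Laplace transform of a positive measure, because
$e^{-\la r}\phi_\la(r)$ is completely monotone in $\la$. The classical argument
of Pringsheim and Landau (see \cite[Chapter II]{Wi}) therefore extends the
identity to $\la<0$. Letting $\la\to-\infty$ confines $F$ to $\Gamma^-$. We
finish, as John did, by uniqueness for the backward Cauchy problem.

\subsubsection*{Outline}
Section \ref{sec:eig} states the properties of the eigenfunctions, including
the rigidity lemma just described. Section \ref{sec:pf} proves them. Theorems
\ref{thmS}, \ref{thmG} and \ref{thmsys} are proved in Sections \ref{sec:S},
\ref{sec:G} and \ref{sec:sys}.

\subsubsection*{Notation}
We write $m'=m/(m-1)$ and $\Box=\pa_t^2-\Delta$, and identify a radial function
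with its profile. Double integrals are taken over $[0,\infty)\times\R^n$, with
respect to $dx\,dt$, unless a domain is shown. Positive constants $c,C$ may
depend on the equation and on the solution, but not on $t$, $x$ or $T$. They
depend on $\la$ only if written $c_\la,C_\la$. The relation $A\simeq B$ means
$cB\le A\le CB$.

\section{Eigenfunctions of $\Delta-V$}\label{sec:eig}

For $\la\in\C$, let $\phi_\la$ be the solution of
\begin{equation}\label{int}
\phi_\la(r)=1+\int_0^rs^{1-n}\int_0^s\rho^{n-1}\big(\la^2+V(\rho)\big)
\phi_\la(\rho)\,d\rho\,ds,
\end{equation}
obtained by Picard iteration. It is a radial $C^2(\R^n)$ solution of
$\Delta\phi_\la=(\la^2+V)\phi_\la$, and it is entire and even in $\la$. Its
derivatives in $x$ up to order two are continuous in $(\la,x)$. For real $\la$
it is at least $1$ and nondecreasing in $r$. When $V=0$ it equals
\[
j_\la(r)=\frac1{|\Sp^{n-1}|}\int_{\Sp^{n-1}}e^{\la r\omega_1}\,d\omega .
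\]

\subsection{Bounds for positive $\la$}
Put $d=\sqrt K$.

\begin{lem}\label{lem1}
For $0<r_1\le r_2$,
\begin{equation}\label{doub}
\phi_0(r_2)\le(r_2/r_1)^d\phi_0(r_1).
\end{equation}
For $\la>0$ and $r>0$ we have $0\le\phi_\la'\le(\la+d/r)\phi_\la$ and
\begin{equation}\label{bd}
\phi_0(r)\le\phi_\la(r)\le C\,\phi_0\big(\min(r,\la^{-1})\big)
(1+\la r)^{-\frac{n-1}2}e^{\la r}.
\end{equation}
\end{lem}

Next we translate this into space-time bounds. On $\Gamma^+\cap\{t\ge1\}$ set
\[
\Theta(t,x)=\frac{\phi_0(r)}{\phi_0(t)},\qquad \sigma=t+R+1-r\ge1 .
\]
By \eqref{doub}, $0<\Theta\le C$. If $V=0$, then $\Theta=1$. For $\alpha>0$
define
\[
b_\alpha(t,x)=\int_0^1\frac{\Phi_\la(t,x)}{\phi_0(1/\la)}\,\la^{\alpha-1}\,d\la ,
\qquad \Phi_\la(t,x)=e^{-\la t}\phi_\la(x).
\]
This is a positive $C^2$ solution of $Pb_\alpha=0$. Apart from the
normalization, it is the test function used in \cite{LT,LLTW}.

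\begin{lem}\label{lem2}
On $\Gamma^+\cap\{t\ge1\}$ and for $0<\la\le1$,
\begin{equation}\label{Phi}
\frac{\Phi_\la}{\phi_0(1/\la)}\le C\,\Theta\,(1+\la t)^{-\frac{n-1}2}e^{-\la\sigma/2}.
\end{equation}
If $m>1$ and $\alpha=\frac{n-1}2-\frac1m>0$, then on the same set
\begin{equation}\label{b}
b_\alpha\simeq\Theta\,t^{-\alpha},\qquad
|\pa_tb_\alpha|\le C\,\Theta\,t^{-\frac{n-1}2}\sigma^{-1/m'}.
\end{equation}
\end{lem}

\subsection{Dependence on the parameter}
Let $\CM$ be the set of entire functions $h$ such that
$(-1)^kh^{(k)}(\la)\ge0$ for all real $\la$ and all $k\ge0$. It contains
$e^{-s\la}$ for $s\ge0$. It is closed under sums, products, nonnegative
multiples and locally uniform limits. It is also closed under integration of a
locally bounded family against a finite positive measure.

\begin{lem}\label{lem3}
For each $r\ge0$, the function $\la\mapsto e^{-\la r}\phi_\la(r)$ belongs to
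$\CM$. Moreover, $|\phi_\la(r)|\le e^{|\la|r}\cosh(dr)$ for $\la\in\C$, and
$\phi_\la\ge j_\la$ for $\la\in\R$.
\end{lem}

Positivity statements of this type are classical in the theory of
transmutation operators; see, for instance, \cite{Tr}. We give a direct proof.

\subsection{Rigidity}
The following lemma takes the place of the sign conditions.

\begin{lem}\label{lem4}
Let $F\in L^1_\loc([0,\infty)\times\R^n)$ be nonnegative and vanish outside
$\Gamma^+$. Let $f,g\in L^1(\R^n)$ vanish for $|x|>R$. If $\CR(\la)=0$ for all
$\la\in(0,1]$, then $F=0$ almost everywhere outside $\Gamma^-$.
\end{lem}

\section{Proof of Lemmas \ref{lem1}--\ref{lem4}}\label{sec:pf}

\subsection{Proof of Lemma \ref{lem1}}
The function $z=r\phi_0'/\phi_0\ge0$ vanishes at $r=0$ and satisfies
\[
rz'=r^2V-(n-2)z-z^2\le K-z^2 .
\]
Hence $z\le d$, which gives \eqref{doub}.

Let $\psi=\phi_\la/\phi_0$ and $a=r^{n-1}\phi_0^2$. Then
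$(a\psi')'=\la^2a\psi$, with $\psi(0)=1$ and $\psi'(0)=0$, so $\psi'\ge0$.
Since $a'\ge0$, the quotient $k=\psi'/\psi$ obeys $k'\le\la^2-k^2$, and so
$k\le\la$. It follows that
\[
\phi_0\le\phi_\la\le e^{\la r}\phi_0,\qquad
0\le\phi_\la'\le(\la+d/r)\phi_\la .
\]
This proves everything except the upper bound in \eqref{bd} for $r\ge1/\la$.

There we put $y=r^{\frac{n-1}2}\phi_\la$ and $h=y'+\la y\ge\la y$. With
$K_1=K+n^2$,
\[
y''=\Big(\la^2+V+\frac{(n-1)(n-3)}{4r^2}\Big)y\le\Big(\la^2+\frac{K_1}{r^2}\Big)y,
\qquad\text{so}\qquad h'\le\Big(\la+\frac{K_1}{\la r^2}\Big)h .
\]
Thus $h(r)\le e^{K_1}e^{\la r}h(1/\la)$. The bounds already proved give
\[
h(1/\la)\le C\la\,y(1/\la)\le C\la^{1-\frac{n-1}2}\phi_0(1/\la).
\]
Since $y\le h/\la$, we obtain
$\phi_\la(r)\le C\phi_0(1/\la)(\la r)^{-\frac{n-1}2}e^{\la r}$, as required.
\qed

\subsection{Proof of Lemma \ref{lem2}}
Let $r_*=\max(r,1/\la)$. Since $\la\le1$, \eqref{bd} gives
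\[
\frac{\Phi_\la}{\phi_0(1/\la)}\le C\,\frac{\phi_0(r)}{\phi_0(r_*)}
(1+\la r)^{-\frac{n-1}2}e^{-\la\sigma}.
\]
From $t\le r+\sigma\le r_*(1+\la\sigma)$ and \eqref{doub} we get
\[
\phi_0(t)\le(1+\la\sigma)^d\phi_0(r_*),\qquad
1+\la t\le(1+\la r)(1+\la\sigma).
\]
The powers of $1+\la\sigma$ are absorbed by $e^{-\la\sigma/2}$, and \eqref{Phi}
follows.

As $0<\alpha<\frac{n-1}2$, \eqref{Phi} yields
\[
b_\alpha\le C\Theta\int_0^\infty(1+\la t)^{-\frac{n-1}2}\la^{\alpha-1}\,d\la
\le C\Theta t^{-\alpha}.
\]
For $\frac1{2t}\le\la\le\frac1t$ we have
$\Phi_\la/\phi_0(1/\la)\ge e^{-1}\phi_0(r)/\phi_0(2t)\ge c\Theta$. Integrating
over this interval gives $b_\alpha\ge c\Theta t^{-\alpha}$. Finally
$\pa_tb_\alpha=-b_{\alpha+1}$, and
\[
b_{\alpha+1}\le C\Theta\,t^{-\frac{n-1}2}\int_0^\infty e^{-\la\sigma/2}\la^{-1/m}\,d\la
\le C\Theta\,t^{-\frac{n-1}2}\sigma^{-1/m'}. \qed
\]

\subsection{Proof of Lemma \ref{lem3}}
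For $r\ge\rho>0$, let $G_\la(r,\rho)$ be the solution of
\[
\pa_r^2G+\frac{n-1}r\pa_rG=\la^2G,\qquad G|_{r=\rho}=0,\qquad \pa_rG|_{r=\rho}=1 .
\]
Put $\nu=\frac{n-2}2$ and $\xi=\ln(r/\rho)$. We claim that
\begin{equation}\label{G}
G_\la(r,\rho)=\rho\,e^{-\nu\xi}\int_0^{\xi}I_0(\la z)\cosh(\nu\theta)\,d\theta,
\qquad z^2=(re^\theta-\rho)(re^{-\theta}-\rho),
\end{equation}
where
\[
I_0(s)=\sum_{k\ge0}\frac{(s^2/4)^k}{(k!)^2}=\frac1\pi\int_0^\pi e^{s\cos\tau}\,d\tau .
\]

To check this, regard $w=I_0(\la z)$ as a function of $(\xi,\theta)$. In the
variables $s_\pm=re^{\pm\theta}$ the series gives
$\pa_{s_+}\pa_{s_-}w=\la^2w/4$, while
$\pa_\xi^2-\pa_\theta^2=4r^2\pa_{s_+}\pa_{s_-}$. Hence
$w_{\xi\xi}-w_{\theta\theta}=\la^2r^2w$. Also $w_\theta=0$ on $\theta=0$. On
$\theta=\xi$ we have $w=1$, and therefore $w_\xi+w_\theta=0$. Let $y(\xi)$ be
the integral in \eqref{G}. Then $y(0)=0$ and $y'(0)=1$. Differentiating twice
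and integrating by parts in $\theta$, we find
\begin{align*}
y''&=\nu\sinh(\nu\xi)+w_\xi(\xi,\xi)\cosh(\nu\xi)
+\int_0^\xi(w_{\theta\theta}+\la^2r^2w)\cosh(\nu\theta)\,d\theta\\
&=(w_\xi+w_\theta)(\xi,\xi)\cosh(\nu\xi)+(\nu^2+\la^2r^2)y
=(\nu^2+\la^2r^2)y .
\end{align*}
This is the equation for $G$ written in terms of $y=\rho^{-1}e^{\nu\xi}G$, so
\eqref{G} holds.

In \eqref{G} we have $0\le z\le r-\rho$. The integral formula for $I_0$
therefore shows that
\begin{equation}\label{GM}
e^{-\la(r-\rho)}G_\la(r,\rho)\in\CM,\qquad
|G_\la(r,\rho)|\le\rho\,\xi\,e^{|\la|(r-\rho)}\le(r-\rho)e^{|\la|(r-\rho)} .
\end{equation}

Now let $\chi=\phi_\la-j_\la$. Variation of constants from a small radius
$\epsilon$ gives
\[
\chi(r)=\frac{\chi(\epsilon)}{j_\la(\epsilon)}j_\la(r)
+\Big(\chi'(\epsilon)-\chi(\epsilon)\frac{j_\la'(\epsilon)}{j_\la(\epsilon)}\Big)
G_\la(r,\epsilon)+\int_\epsilon^rG_\la(r,\rho)V(\rho)\phi_\la(\rho)\,d\rho .
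\]
The first two terms tend to zero with $\epsilon$. Iterating the resulting
Volterra equation, we obtain $\phi_\la=\sum_{k\ge0}\phi^{(k)}_\la$, where
\[
\phi^{(0)}_\la=j_\la,\qquad
\phi^{(k+1)}_\la(r)=\int_0^rG_\la(r,\rho)V(\rho)\phi^{(k)}_\la(\rho)\,d\rho .
\]
Indeed, \eqref{GM} and $V\le K$ give
$|\phi^{(k)}_\la(r)|\le e^{|\la|r}(dr)^{2k}/(2k)!$, and the remainder in the
iteration tends to zero for the same reason. The series thus converges locally
uniformly, and its sum obeys the stated upper bound.

Clearly $e^{-\la r}j_\la(r)\in\CM$. Since $V\ge0$, \eqref{GM} and induction
give $e^{-\la r}\phi^{(k)}_\la(r)\in\CM$ for every $k$. So the sum is in $\CM$.
For real $\la$ every term is nonnegative, whence $\phi_\la\ge j_\la$. \qed

\subsection{Proof of Lemma \ref{lem4}}
For $(t,x)\in\Gamma^+$, Lemma \ref{lem3} shows that
\[
h(\la;t,x):=e^{-\la R}\Phi_\la(t,x)=e^{-\la(t+R-r)}\cdot e^{-\la r}\phi_\la(r)
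\]
belongs to $\CM$. Hence $h(1-z;t,x)=\sum_{k\ge0}h_k(t,x)z^k$ for all $z$, with
continuous coefficients $h_k\ge0$. By Tonelli's theorem,
\begin{equation}\label{ton}
\iint F\,h(1-z;t,x)=\sum_{k\ge0}z^k\iint F\,h_k\qquad\text{for all }z\ge0,
\end{equation}
as an identity in $[0,\infty]$. The function
\[
D(\la)=-e^{-\la R}\int_{\R^n}(g+\la f)\phi_\la\,dx
\]
is entire. By hypothesis, the left side of \eqref{ton} equals $D(1-z)$ for
$0\le z<1$. So the numbers $\iint Fh_k$ are finite, and they are the Taylor
coefficients of the entire function $D(1-z)$. Consequently both sides of
\eqref{ton} equal $D(1-z)$ for \emph{all} $z\ge0$.

Take $z=1+\mu$ with $\mu>0$. Since $\phi_{-\mu}=\phi_\mu$, the upper bound in
Lemma \ref{lem3} gives
\[
\iint F\,e^{\mu t}\phi_\mu=-\int_{\R^n}(g-\mu f)\phi_\mu\,dx\le C(1+\mu)e^{\mu R},
\]
with $C$ independent of $\mu$. Fix $\delta\in(0,1)$. Keeping only the cap
$\omega_1\ge1-\delta$ in the definition of $j_\mu$, we have
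$\phi_\mu\ge j_\mu\ge c_\delta e^{\mu(1-\delta)r}$. Therefore
\[
\iint F\,e^{\mu(t+(1-\delta)r-R)}\le C_\delta(1+\mu).
\]
Letting $\mu\to\infty$ shows that $F=0$ almost everywhere on
$\{t+(1-\delta)r>R\}$. Now let $\delta\to0$. \qed

\section{Proof of Theorem \ref{thmS}}\label{sec:S}

\subsection{Test function method}
Until the end of Section \ref{sec:third}, $m>1$ is fixed and
$u\in L^m_\loc([0,\infty)\times\R^n)$ is any global weak solution of
\eqref{main} with $F\ge0$. We assume no relation between $F$ and $u$, so that
the estimates can be used again for systems.

Choose a smooth nonincreasing function $\eta$ with $\eta=1$ on $[0,\frac12]$
and $\eta=0$ on $[1,\infty)$. Fix an integer $k\ge2m'$, and put
$\zeta_T(t)=\eta(t/T)^k$ for $T\ge2$. Then $\zeta_T$ increases to $1$ as
$T\to\infty$, and
\[
T|\zeta_T'|+T^2|\zeta_T''|\le C\zeta_T^{1/m}\mathbf 1_{[T/2,T]} .
\]
Define
\[
\Gamma_T=\Gamma^+\cap\{T/2\le t\le T\},\qquad
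J_m(u;T)=\iint_{\Gamma_T}|u|^m\zeta_T\Theta,\qquad
\kappa(m)=n-\frac{n-1}2m .
\]

Suppose that $\Phi\in C^2$ solves $P\Phi=0$ and that
$T^{-2}|\Phi|+T^{-1}|\Phi_t|\le\Theta H$ on $\Gamma_T$, for some function $H$.
We insert $\Psi=\zeta_T\Phi$ in \eqref{weak}. Since
$P\Psi=\zeta_T''\Phi+2\zeta_T'\Phi_t$ and $\Theta\le C\Theta^{1/m}$, H\"older's
inequality gives
\begin{equation}\label{key}
\Big|\iint F\zeta_T\Phi+\CD(\Phi)\Big|\le C\,J_m(u;T)^{1/m}\,\|H\|_{L^{m'}(\Gamma_T)} .
\end{equation}
To compute norms we use that, for $h\ge0$,
\begin{equation}\label{vol}
\iint_{\Gamma_T}h(\sigma)\le CT^n\int_1^{T+R+1}h(s)\,ds .
\end{equation}

\subsection{First test function: $\phi_0$}
Take $\Phi=\phi_0(r)/\phi_0(T)$. By \eqref{doub}, $\Phi\simeq\Theta$ on
$\Gamma_T$, so we may choose $H=CT^{-2}$. Also $|\CD(\Phi)|\le C$, because
$\phi_0(T)\ge1$. Thus
\begin{equation}\label{first}
\iint_{\Gamma_T}F\zeta_T\Theta\le C+C\,T^{\frac{n+1}{m'}-2}J_m(u;T)^{1/m}.
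\end{equation}

\subsection{Second test function: $\Phi_\la$}
Take $\Phi=\Phi_\la$ with $\la\in(0,1]$. By \eqref{Phi} we may choose
$H=C_\la T^{-\frac{n+1}2}e^{-\la\sigma/2}$. By \eqref{vol}, its norm is at most
\[
C_\la T^{\frac n{m'}-\frac{n+1}2}=C_\la T^{-\kappa(m)/m}.
\]
By monotone convergence, the left side of \eqref{key} tends to
$|\CR(\la)|\in[0,\infty]$ as $T\to\infty$. Hence
\begin{equation}\label{second}
\CR(\la)\ne0\quad\Longrightarrow\quad
J_m(u;T)\ge c_\la T^{\kappa(m)}\ \text{ for all large }T .
\end{equation}
The sign of $\CR(\la)$ does not matter here, and the value $+\infty$ is
allowed.

\subsection{Third test function: $b_\alpha$}\label{sec:third}
Assume $\alpha=\frac{n-1}2-\frac1m>0$, take $\Phi=b_\alpha$, and set
\[
X(T)=\iint F\zeta_Tb_\alpha,\qquad Z(T)=\iint_{\Gamma_T}F\zeta_Tb_\alpha .
\]
We have $2+\alpha=\frac{n+1}2+\frac1{m'}$, and $\sigma\le CT$ on $\Gamma_T$. So
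by \eqref{b} we may choose $H=CT^{-\frac{n+1}2}\sigma^{-1/m'}$. Then
\eqref{key} and \eqref{vol} give
\begin{equation}\label{third}
X(T)\le C+C(\ln T)^{1/m'}\big(T^{-\kappa(m)}J_m(u;T)\big)^{1/m}.
\end{equation}
We shall combine this with the next lemma. Its proof is the averaging argument
of \cite{ISW}, which is also used in \cite{LLTW}.

\begin{lem}\label{lemode}
Let $s>1$ and $\theta<1$. The inequalities
\[
Z(T)\ge c,\qquad X(T)\le C(\ln T)^\theta Z(T)^{1/s}
\]
cannot both hold for all large $T$.
\end{lem}

\begin{proof}
Suppose they hold for $T\ge T_0\ge2$. The function $Z$ is continuous. For
$S\le T$ we have $\zeta_S\le\zeta_T$, and $(t,x)\in\Gamma_S$ forces
$t\le S\le2t$. Therefore
\[
Y(T):=\int_{T_0}^TZ(S)\,\frac{dS}S
\le\iint F\zeta_Tb_\alpha\int_t^{2t}\frac{dS}S=X(T)\ln2 .
\]
For $\tau>\ln T_0$, the function $y(\tau)=Y(e^\tau)$ thus satisfies $y'\ge c$
and $y'\ge c\,y^s\tau^{-\theta s}$. Dividing the second inequality by $y^s$ and
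integrating over $[\tau,2\tau]$ gives $y(\tau)^{1-s}\ge c\,\tau^{1-\theta s}$.
The first gives $y(\tau)^{1-s}\le C\tau^{1-s}$ for large $\tau$. These bounds
are incompatible, since $\theta<1$.
\end{proof}

\subsection{Combination: proof of (a)}
Now let $m=p$ and $F\ge|u|^p$, and write $J=J_p(u;T)$. Direct computation shows
that
\begin{equation}\label{exp}
\kappa(p)-(n+1-2p')=\frac{\gamma(p,n)}{2(p-1)},\qquad
\kappa(p)-\Big(\frac{n-1}2-\frac1p\Big)=\frac{\gamma(p,n)}{2p}.
\end{equation}
At $p=p_S(n)$ we have $\frac{n-1}2=\frac{p+1}{p(p-1)}>\frac1p$, so
$\kappa(p_S(n))>0$. Since $\kappa$ is decreasing, $\kappa(p)>0$ for all
$p\le p_S(n)$.

Suppose that $\CR(\la)\ne0$ for some $\la\in(0,1]$, and fix this $\la$. By
\eqref{second}, $J\ge cT^{\kappa(p)}$ for large $T$, so $J\to\infty$. The left
side of \eqref{first} is at least $J$, and the additive constant there can be
absorbed. We get
\[
cT^{\kappa(p)}\le J\le CT^{n+1-2p'}\qquad\text{for large }T .
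\]
If $p<p_S(n)$, then $\gamma(p,n)>0$, and this contradicts \eqref{exp}.

If $p=p_S(n)$, then $\alpha=\frac{n-1}2-\frac1p=\kappa(p)>0$. By \eqref{b},
\[
Z(T)\ge cT^{-\kappa(p)}J\ge c\qquad\text{for large }T .
\]
Hence \eqref{third} gives $X(T)\le C(\ln T)^{1/p'}Z(T)^{1/p}$ for large $T$,
which contradicts Lemma \ref{lemode}.

We conclude that $\CR(\la)=0$ for every $\la\in(0,1]$. By Lemma \ref{lem4}, $F$
vanishes outside $\Gamma^-$. Since $|u|^p\le F$, so does $u$.

\subsection{Backward uniqueness: proof of (b)}\label{sec:back}
Let $E$ be the fundamental solution of $\Box$ supported in $\{t\le-|x|\}$.
Suppose that $u\in L^1$ vanishes outside $\Gamma^-$ and that $\Box u=H$ in
$\{t>0\}$, with $H\in L^1$. Then, for every $t_0>0$,
\begin{equation}\label{duh}
u=E*(\mathbf 1_{\{t>t_0\}}H)\qquad\text{in }\{t>t_0\}.
\end{equation}
Indeed, the extension of $u$ by zero has compact support, so it equals
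$E*\Box u$. A source supported in $\{t\le t_0\}$ contributes nothing in
$\{t>t_0\}$.

Put $\ell=\frac{2(n+1)}{n-1}$. We use Strichartz's inequality
\cite{St} (see also \cite[Chapter IV]{So}), valid for $n\ge2$:
\[
\|E*H\|_{L^\ell(\R^{1+n})}\le C\|H\|_{L^{\ell'}(\R^{1+n})} .
\]
Under the hypotheses of (b), $\Box u=Qu$ with
$Q=(|u|^{p-1}\operatorname{sgn}u-V)\mathbf 1_{\Gamma^-}$. Since
$p\le p_S(n)<1+\frac4{n-1}$, we have $(p-1)\frac{n+1}2<\ell$, and so
$Q\in L^{\frac{n+1}2}$.

Let $t_1\in[0,R]$ be the least number such that $u=0$ almost everywhere in
$\{t>t_1\}$. Suppose $t_1>0$. As $\frac1{\ell'}=\frac1\ell+\frac2{n+1}$,
\eqref{duh} and H\"older's inequality give, for $0<t_0<t_1$,
\[
\|u\|_{L^\ell(t>t_0)}\le C\|Q\|_{L^{\frac{n+1}2}(t_0<t<t_1)}\|u\|_{L^\ell(t>t_0)} .
\]
For $t_0$ close to $t_1$ this forces $u=0$ in $\{t>t_0\}$, against the choice
of $t_1$. Hence $u=0$ and $F=0$. Then \eqref{weak} says that $\CD(\Psi)=0$ for
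all $\Psi$, that is, $f=g=0$. \qed

\section{Proof of Theorem \ref{thmG}}\label{sec:G}

\subsection{Reduction to differential inequalities}
We follow the approach of \cite{Z01}. Fix $\la\in(0,1]$; constants in this
section may depend on it. Let $A(t)=\int u\phi_\la\,dx$. Testing \eqref{weak}
with products $\chi(t)\phi_\la(x)$ shows that $A\in W^{2,1}_\loc([0,\infty))$
and
\[
A''-\la^2A=\int F\phi_\la\,dx,\qquad
A(0)=\int f\phi_\la\,dx,\qquad A'(0)=\int g\phi_\la\,dx .
\]
Set $B_0=e^{-\la t}A'$, $B_1=\la e^{-\la t}A$ and $M=B_0+B_1$. Then
\begin{equation}\label{M}
M'=\int F\Phi_\la\,dx\ge0,\qquad B_1'+2\la B_1=\la M,\qquad
\lim_{t\to\infty}M(t)=\CR(\la).
\end{equation}
In particular, for $t\ge s\ge0$,
\begin{equation}\label{B}
B_1(t)=e^{-2\la(t-s)}B_1(s)+\la\int_s^te^{-2\la(t-\tau)}M(\tau)\,d\tau .
\end{equation}

For almost every $t$ we have $|B_0|\le\int|u_t|\Phi_\la\,dx$. To treat $B_1$,
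consider the vector field
\[
\Xi(x)=\frac x{r^n}\int_0^r\rho^{n-1}\phi_\la(\rho)\,d\rho ,
\]
whose divergence is $\phi_\la$. By \eqref{int} and Lemma \ref{lem1},
$|\Xi|\le\min(r\phi_\la,\la^{-2}\phi_\la')\le C\phi_\la$. An integration by
parts gives $|B_1|\le C\int|\nabla u|\Phi_\la\,dx$.

By \eqref{Phi}, $\int_{|x|\le t+R}\Phi_\la\,dx\le Ct^{\frac{n-1}2}$ for
$t\ge1$. Since $\frac{(n-1)(p-1)}2\le1$, H\"older's inequality now yields
\begin{equation}\label{ode}
M'\ge\frac ct\big(a_0|B_0|^p+a_1|B_1|^p\big)\qquad\text{for almost every }t\ge1 .
\end{equation}

\subsection{Vanishing of $\CR(\la)$}
Suppose first that $\CR(\la)$ is finite. By \eqref{B}, $B_1\to\CR(\la)/2$, and
hence also $B_0\to\CR(\la)/2$. As $M'$ is integrable and $1/t$ is not,
\eqref{ode} forces $\CR(\la)=0$.

It remains to exclude $M(t)\to\infty$. Assume that this happens, and that
$a_0>0$. Since $M$ is nondecreasing, \eqref{B} with $s=0$ gives
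$B_1\le\frac34M$ for large $t$. Thus $B_0\ge M/4$ and $M'\ge cM^p/t$ for large
$t$. This is impossible for a positive function defined on a half-line.

Assume instead that $a_1>0$. We use a doubling argument, in the spirit of
\cite{LZ}. By \eqref{B}, $B_1\to\infty$, so $B_1$ and $M$ are positive for
large times. For large $s$ and $0<\delta\le1$, \eqref{B} then gives
\[
B_1(t)\ge\tfrac12\big(1-e^{-2\la\delta}\big)M(s)\ge c\,\delta M(s)
\qquad\text{for all }t\ge s+\delta .
\]
For large $k$, let $t_k\ge1$ be the first time at which $M=2^k$, and put
$\delta_k=2^{-k(p-1)/(2p)}$. By \eqref{ode},
\[
M'(t)\ge\frac ct\,(\delta_k2^k)^p=\frac ct\,2^{k(p+1)/2}
\qquad\text{for almost every }t\ge t_k+\delta_k .
\]
Since $M(t_{k+1})-M(t_k)=2^k$, it follows that
\[
\ln t_{k+1}\le\ln(t_k+\delta_k)+C2^{-k(p-1)/2}
\le\ln t_k+\delta_k+C2^{-k(p-1)/2}.
\]
So the sequence $t_k$ is bounded. This contradicts the continuity of $M$ on
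$[0,\infty)$.

\subsection{Conclusion}
We have shown that $\CR(\la)=0$ for all $\la\in(0,1]$. By Lemma \ref{lem4},
$F=0$ outside $\Gamma^-$.

If $a_1>0$, then for almost every $t$ the function $u(t,\cdot)$ is constant on
the connected set $\{|x|>R-t\}$. It vanishes for large $|x|$, so the constant
is zero.

If $a_0>0$, then $u_t=0$ outside $\Gamma^-$, so there $u$ equals a function
$u_*(x)$. Looking at times $t>R$, we see that $u_*\in L^p(\R^n)$ has compact
support and solves $\Delta u_*=Vu_*$. Elliptic regularity gives $u_*\in H^2$.
Then $\int(|\nabla u_*|^2+Vu_*^2)\,dx=0$, and $u_*=0$.

In both cases $u$ vanishes outside $\Gamma^-$. Now let $u$ be locally
Lipschitz. Then $H=\Box u=F-Vu$ satisfies $|H|\le C(|u|+|\nabla_{t,x}u|)$. By
\eqref{duh} and the energy inequality, for almost every $t\in(0,R)$,
\begin{equation}\label{en}
\|u(t)\|_{L^2}+\|\nabla_{t,x}u(t)\|_{L^2}\le C\int_t^R\|H(s)\|_{L^2}\,ds .
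\end{equation}
Gronwall's inequality gives $u=0$. \qed

\section{Proof of Theorem \ref{thmsys}}\label{sec:sys}

We use one cut-off $\zeta_T$ for both equations, with $k\ge2q'\ge2p'$. Write
$J_u=J_q(u;T)$, $J_v=J_p(v;T)$ and $\kappa=\kappa(q)$.

The quantity $\Lambda$ decreases with $p$, and equals $\frac{q+1}{q(q-1)}$ at
$p=q$. So $\Lambda\ge\frac{n-1}2$ implies $q\le p_S(n)$, and hence $\kappa>0$.
Define
\[
\alpha=n-1-\frac1q-\Lambda,\qquad \beta=n-q\Lambda .
\]
These numbers satisfy
\[
\frac{n+1}{q'}-2+\frac\beta q=\alpha,\qquad
\frac{n+1}{p'}-2+\frac\alpha p=\beta,\qquad
\kappa-\beta=q\Big(\Lambda-\frac{n-1}2\Big).
\]
Put $U=T^{-\beta}J_u$ and $W=T^{-\alpha}J_v$. Applying \eqref{first} to $u$
with $m=q$, and to $v$ with $m=p$, we obtain
\begin{equation}\label{two}
J_v\le C+CT^\alpha U^{1/q},\qquad J_u\le C+CT^\beta W^{1/p}.
\end{equation}

Let $\CR$ be the quantity \eqref{rad} for the equation $Pu=|v|^p$. Suppose that
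$\CR(\la)\ne0$ for some $\la\in(0,1]$, and let $T$ be large. By \eqref{second},
$J_u\ge cT^\kappa\to\infty$. The second inequality in \eqref{two} then gives
$U\le CW^{1/p}$, and so $J_v\ge cT^{\mu}$ with
\[
\mu=\alpha+p(\kappa-\beta)=n+1+p-\frac{n-1}2pq .
\]
If $(n-1)q\le2$, then clearly $\mu>0$. Otherwise $\Lambda\ge\frac{n-1}2$ gives
$\mu\ge\frac{n-1}2-\frac1q>0$. Hence $J_v\to\infty$, and the first inequality
in \eqref{two} gives $W\le CU^{1/q}$. Altogether,
\begin{equation}\label{UW}
cT^{\kappa-\beta}\le U\le CW^{1/p}\le CU^{1/(pq)} .
\end{equation}

\subsection{Subcritical case}
Since $pq>1$, \eqref{UW} shows that $U$ is bounded. If $\Lambda>\frac{n-1}2$,
then $\kappa>\beta$, and this contradicts the lower bound in \eqref{UW}.

\subsection{Critical case}
Let $\Lambda=\frac{n-1}2$. Then $\beta=\kappa$ and
$\alpha=\frac{n-1}2-\frac1q$. We have $\alpha>0$, because
$\frac{n-1}2pq=\frac{n-1}2+p+2+\frac1q>p$. So Section \ref{sec:third} applies
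to $u$, with $m=q$ and $F=|v|^p$. By \eqref{b} and \eqref{UW},
$Z(T)\simeq W\ge cU^p\ge c$. Then \eqref{third} gives
\[
X(T)\le C+C(\ln T)^{1/q'}U^{1/q}\le C(\ln T)^{1/q'}Z(T)^{1/(pq)},
\]
which contradicts Lemma \ref{lemode}.

\subsection{Conclusion}
In both cases $\CR$ vanishes on $(0,1]$. By Lemma \ref{lem4}, $v=0$ outside
$\Gamma^-$. On the open set $\{t>0,\ t+|x|>R\}$ we then have $|u|^q=Pv=0$ as
well. If $u$ and $v$ are locally bounded, then
$|\Box u|+|\Box v|\le C(|u|+|v|)$. Applying \eqref{en} to both functions and
using Gronwall's inequality, we get $u=v=0$. \qed

\end{document}
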